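\documentclass[12pt]{article}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage[all]{xy}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Si}{\Sigma^{\infty}}
\newcommand{\Sp}{\Sigma^{\infty}_{+}}
\newcommand{\wti}{\widetilde}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\tfib}{tfib}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Match}{Match}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{example}[thm]{Example}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{thmA}{Theorem A}
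\newtheorem*{thmB}{Theorem B}

\title{Finite Spectra in the Classifying Spaces of Finite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}
Most of what is known about the Morava $E$-theory of a general finite group $G$ comes from character theory. Hopkins, Kuhn, and Ravenel \cite{hkr} describe $E_n^*(BG)$ rationally by class functions on commuting $n$-tuples. Stapleton \cite{tgcm} shows that, for each $t<n$, a flat base change turns $E_n^*(BG)$ into the height $t$ cohomology of an iterated free loop space of $BG$. In \cite{twisted} he refines this by including the rotation of loops.

For $t=0$ and $t=1$ these theorems are strong constraints, because the rational cohomology and the $p$-adic $K$-theory of a finite group are even and torsion-free. For $t\geq 2$ the target is again built from the cohomology of finite groups at a height of at least two. The basic question of what such a cohomology group can look like is moved to a lower height, but it is not answered.

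Hopkins, Kuhn, and Ravenel conjectured that $K(n)^*(BG)$ is always even, which would make $E_n^*(BG)$ free. Kriz \cite{kriz} found a counterexample for $p=3$ and $n=2$. Kriz and Lee \cite{krizlee} extended it to all odd $p$ and all $n\geq 2$. These are calculations with one family of groups, the Sylow $p$-subgroups of $GL_4(\F_p)$, and they leave open which modules occur.

In this paper we show that the constraints from heights $0$ and $1$ are the only ones that a finite spectrum has to satisfy in order to split off a classifying space. Recall that a finite $p$-local spectrum has type at least $2$ if it is acyclic for $K(0)$ and $K(1)$. Our main result is the following.

\begin{thmA}
Let $p$ be odd, let $n\geq 1$, and let $F$ be a finite $p$-local spectrum. The following are equivalent.
\begin{enumerate}
\item $F$ has type at least $2$.
\item For every sufficiently large $d$ there are a finite $p$-group $G$ and a map
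\[
\Sigma^d F\longrightarrow \Si BG
\]
that becomes a split monomorphism of $MU$-modules after smashing with $MU$, and also becomes a split monomorphism after $E(n)$-localization.
\item For some $d$ and some finite group $G$, either $MU\wedge\Sigma^dF$ is a retract of the $MU$-module $MU\wedge\Si BG$, or $L_n\Sigma^dF$ is a retract of $L_n\Si BG$.
\end{enumerate}
\end{thmA}

The statement about $MU$ involves no chromatic localization. One group $G$ therefore contains the cohomology of $F$ as a summand in $BP$, and in $E_n$ and $K(n)$ for all $n$ at once. In particular, $E_n^*(BG)$ can have $p$-torsion of any exponent in either parity, and each of the primes $(p,u_1,\ldots,u_{h-1})$ with $2\leq h\leq n$ can be an associated prime.

In the $K(n)$-local category no suspension is needed.

\begin{thmB}
Let $p$ be odd, let $n\geq 2$, and let $F$ be a rationally trivial finite $p$-local spectrum. Then $L_{K(n)}F$ is a retract of $L_{K(n)}\Sp BG$ for some finite group $G$ if and only if $F$ has type at least $2$. In that case $G$ may be taken to be a $p$-group.
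\end{thmB}

These results may be compared with the theorem of Kan and Thurston \cite{kt}, which says that every connected space has the homology of a discrete group.

The proof has two parts. First we show that every finite spectrum is, up to suspension, a stable retract of a two-step nilmanifold. Then we replace the fundamental group of the nilmanifold by a finite group. Passing to a finite quotient does not suffice for this, since already the circle $B\Z$ maps to zero in the reduced Morava $K$-homology of $B\Z/p^k$. We add more circles and pass to a central extension of Heisenberg type. Its relevant representations have dimension $p^k$, while the series $[p^k](y)$ vanishes to order $p^{2k}$ modulo $(p,v_1)$. The gap between these two numbers lets us extend the required cohomology classes over the finite group. At height one the gap closes, as it must.

Several ingredients come from elsewhere. The use of projective bundles to shrink isotropy groups goes back to Quillen \cite{quillen} and \cite{hkr}, and we use it in the quantitative spirit of Mathew, Naumann, and Noel \cite{mnn}. The connection between matching complexes and the homology of two-step nilpotent Lie algebras is classical; see \cite{wachs}. The operations on graphs in Section \ref{matching} are variants of those of Ehrenborg and Hetyei \cite{eh}, Csorba \cite{csorba}, and Barmak \cite{barmak}.

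We do not treat $p=2$. The splittings of Section \ref{nil} average over a $2$-group and use that the Hopf map $\eta$ vanishes at odd primes.

\section{Notation and Conventions}\label{notation}
The prime $p$ is odd and all spectra, including $MU$, are localized at $p$. We write $S$ for the sphere, $X^\vee$ for the dual of $X$, and $\End(F)=F^\vee\wedge F$. If $F$ has type at least $2$, then a power of $p$ kills $F$, and a power of $v_1$ acts as zero on the $MU$-module $MU\wedge F$. The second claim holds because $v_1^{-1}MU$ has the Bousfield class of $K(0)\vee K(1)$ \cite{rav84}.

Fix $n$. The letter $R$ denotes either $MU$ or $L_nS$. A map is $R$-null, or $R$-split, if after smashing with $R$ it is a null map, or a split monomorphism, of $R$-modules. Let $\overline{MU}$ be the fiber of $S\to MU$. By the theorem of Hopkins and Ravenel, $L_n$ is smashing and there is an integer $N=N(n,p)\geq 1$ such that
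\[
\overline{MU}^{\wedge N}\longrightarrow S \quad\text{is $L_nS$-null.}
\]
See \cite[Chapter 8]{rav92}, and \cite{mathew} for this formulation. We fix such an $N$.

A local system on a space $B$ is a functor from $B$ to spectra. A spectrum also denotes the corresponding constant local system, and we suppress pullbacks from the notation. For $X\to B$ we write $S[X]$ for the local system of suspension spectra of the fibers.

A space $Z$ with an action of a group $\Gamma$ gives a local system $Z_+$ on $B\Gamma$, and a cofiber sequence
\[
Z_+\longrightarrow S\overset{a_Z}{\longrightarrow} S^Z.
\]
For a join we have $S^{Z*Z'}=S^Z\wedge S^{Z'}$. If there is an equivariant map $Z\to Z'$, then $a_{Z'}$ factors through $a_Z$. For a local system $A$, the map $A\wedge a_Z$ is null if and only if $A\wedge Z_+\to A$ has a section.

Let $G$ be finite. The ring $MU^*(BG)$ acts on every local system of $MU$-modules on $BG$. For a finite $G$-set $\Omega$, the annihilator of $MU\wedge a_\Omega$ is the ideal of transfers from the stabilizers of $\Omega$. We write $I$ for the ideal $(p,v_1)\subset MU^*(BG)$.

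\section{Nilmanifolds}\label{nil}
\subsection{Matching Complexes}\label{matching}
A cube on a finite set $E$ is a functor from the poset of subsets of $E$ to spectra. We write $\tfib$ for the total fiber, and we form smash products of cubes on $E$ pointwise.

For a simplicial complex $\cK$ on $E$, let $1_\cK$ be the quotient of the constant cube $S$ that equals $S$ on $\cK$ and $0$ elsewhere. If a cube $X$ vanishes outside $\cK$, and $X(\emptyset)\to X(\sigma)$ is an equivalence for all $\sigma\in\cK$, then $X\simeq X(\emptyset)\wedge 1_\cK$. Put
\[
\theta(\cK)=\tfib(1_\cK)\simeq \fib\big(S\to(\Sp|\cK|)^\vee\big)=(S^{|\cK|})^\vee .
\]

We attach three complexes to a finite graph $\cG$. The faces of $\Ind(\cG)$ are the sets of pairwise non-adjacent vertices. The faces of $\Match(\cG)$ are the sets of pairwise disjoint edges. The star of a vertex is the set of edges at that vertex, and the faces of $\cE(\cG)$ are the sets of edges that contain no star.

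\begin{prop}\label{match}
Every finite spectrum is, up to suspension, a retract of $\theta(\Match(\cG))$ for a bipartite graph $\cG$.
\end{prop}
\begin{proof}
We may assume that the spectrum is nonzero. Up to suspension it is $\theta(\cK)$ for a finite simplicial complex $\cK$. The barycentric subdivision of $\cK$ is $\Ind(\cG)$, where $\cG$ is the incomparability graph of the nonempty faces. We proceed in three steps.

\medskip\noindent
1. The spectra $\theta(\Ind(\cG))$ and $\theta(\cE(\cG))$ agree up to suspension. Let $E$ be the set of edges. For a set $A$ of vertices, let $U_A$ be the subcube of the constant cube on $E$ supported on those sets that contain every edge meeting $A$. Then
\[
1_{\cE(\cG)}\simeq\bigwedge_v\cofib(U_{\{v\}}\to S),
\]
which is the total cofiber of $A\mapsto U_A$. If some edge misses $A$, then $U_A$ is constant in the direction of that edge and $\tfib(U_A)=0$. Otherwise $\tfib(U_A)=\Sigma^{-|E|}S$, and the complement of $A$ is independent. As a function of the complement of $A$, the cube $\tfib(U_A)$ is therefore $\Sigma^{-|E|}1_{\Ind(\cG)}$. This proves the claim.

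\medskip\noindent
2. Let $\cG'$ be obtained from $\cG$ by replacing a vertex $v$ with a path of three edges $i,j,k$ from $v'$ to $v''$. Divide the star of $v$ as $A\sqcup B$, and attach $A$ to $v'$ and $B$ to $v''$. We claim that
\[
\theta(\cE(\cG'))\simeq\Sigma^{-1}\theta(\cE(\cG)).
\]
Let $\sigma\subset E$ contain no star of a vertex other than $v$. The sets $\tau\subset\{i,j,k\}$ with $\sigma\cup\tau\in\cE(\cG')$ form a complex. It is the disjoint union of the point $j$ and a simplex. The simplex has the vertex $i$ if $A\not\subset\sigma$, and the vertex $k$ if $B\not\subset\sigma$. It is empty exactly when $\sigma$ contains the star of $v$. Taking total fibers of $1_{\cE(\cG')}$ in the directions $i,j,k$ thus gives $\Sigma^{-1}1_{\cE(\cG)}$, and the claim follows.

Using this operation with $|B|=2$, we reduce all degrees to at most $3$. Using it with $|B|=1$, we then replace every edge by a path of length four. We may now assume that $\cG$ is bipartite, that its degrees are at most $3$, and that no two vertices of degree $3$ are adjacent.

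\medskip\noindent
3. Form $\cG^*$ by replacing each vertex of degree $q$ with $q-1$ copies, and by joining two copies when the original vertices are adjacent. This graph is bipartite. The permutations of the copies form a $2$-group $H$ acting on $\cG^*$.

Every edge of $\cG$ has an endpoint with at most one copy. Hence a matching of $\cG^*$ projects injectively to $E$, and its image is a face of $\cE(\cG)$. Conversely, a lift of a face $\sigma$ is a choice, at each vertex, of an injection from the edges of $\sigma$ at that vertex to the set of copies. Such lifts exist and form a single $H$-orbit. Thus
\[
|\Match(\cG^*)|/H\cong|\cE(\cG)|.
\]
Since $p$ is odd, averaging over $H$ is an idempotent on $S^{|\Match(\cG^*)|}$. Its image maps to $S^{|\cE(\cG)|}$ by a homology isomorphism. Dualizing finishes the proof.
\end{proof}

\subsection{The Stable Splitting}
Let $\cG$ be a bipartite graph with vertex set $V=V_0\sqcup V_1$ and edge set $E$. Let $\xi_v$ be the degree one class of the $v$th factor of the torus $T^V$.

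\begin{definition}
For an edge $e=vw$, let $P_e\to T^V$ be the circle bundle with Euler class $\xi_v\xi_w$. Let $\cN(\cG)$ be the fiber product of the $P_e$ over $T^V$.
\end{definition}

This is an aspherical manifold. The bundles are trivial over $T^{V_0}$ and over $T^{V_1}$, so
\[
\pi_1\cN(\cG)\cong L\rtimes\Z^{V_0},\qquad L=\Z^{V_1}\oplus\Z^E,
\]
and $\Z^{V_0}$ acts unipotently on $L$.

\begin{prop}\label{split}
A suspension of $\theta(\Match(\cG))$ is a retract of $\Sp\cN(\cG)$. Consequently every finite spectrum is, up to suspension, a retract of $\Sp B(L\rtimes\Z^m)$ for a lattice $L$ with a unipotent action of $\Z^m$.
\end{prop}
\begin{proof}
The spectrum $\Sp\cN(\cG)$ is the colimit over $T^V$ of $\bigwedge_eS[P_e]$. We will rewrite it in terms of cubes.

A local system on a circle is a spectrum with an automorphism. For an arrow $f:X_0\to X_1$, let $u(f)$ be the local system $X_0\oplus X_1$ with automorphism $1+f$. The functor $u$ is exact. Applied in each direction, it turns a cube into a local system on a torus.

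\medskip\noindent
1. We begin with the edges. The cofiber sequence of arrows
\[
(0\to S)\longrightarrow(S=S)\longrightarrow(S\to 0)
\]
has a boundary map $\epsilon:(S\to0)\to(0\to\Sigma S)$. The map $u(\epsilon):S\to\Sigma S$ is a generator of the first stable cohomotopy group of the circle. Let $Q$ be the square given by the fiber of the external product $\epsilon\boxtimes\epsilon$. Its entries are $S$, $0$, $0$, $\Sigma S$. It is cartesian, because $\tfib(\epsilon)$ is an equivalence. Moreover $u(Q)=\fib(\xi_v\xi_w:S\to\Sigma^2S)$.

On the other hand, $S[P_e]$ is the fiber of the Euler class of a line bundle on a $2$-torus. The local system of Thom spectra of this line bundle is constant, since $\pi_1S=0$. The second stable cohomotopy group of the $2$-torus is $H^2$. Hence $S[P_e]\simeq u(Q)$.

We record one property of $Q$. For any square $Y$, with initial entry $Y_{00}$ and final entry $Y_{11}$, there is a natural equivalence
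\begin{equation}\label{wire}
\tfib(Q\wedge Y)\simeq\fib(Y_{00}\to Y_{11}).
\end{equation}
Indeed, the map $Q\wedge Y\to Q\wedge Y_{11}$ has a cartesian target, and its fiber is concentrated in the initial entry.

\medskip\noindent
2. Next consider a vertex of degree $q$, and let $X$ be a $q$-cube in a stable $\infty$-category. The local system $u(X)$ is $\bigoplus_\sigma X(\sigma)$ with commuting automorphisms $t_i=1+f_i$, where $f_i$ is the sum of the structure maps in direction $i$. Its colimit over the diagonal circle is
\[
\Phi(X)=\cofib(t_1\cdots t_q-1).
\]
We claim that $W(X)=\cofib\big(X(\emptyset)\to\bigoplus_iX(\{i\})\big)$ is a natural retract of $\Phi(X)$. Consider
\[
\xymatrix{
X(\emptyset)\ar[r]\ar[d]_{(f_i)} & \bigoplus_\sigma X(\sigma)\ar[r]\ar[d]^{t_1\cdots t_q-1} & X(\emptyset)\ar[d]^{(f_i)}\\
\bigoplus_iX(\{i\})\ar[r]^{\lambda} & \bigoplus_\sigma X(\sigma)\ar[r] & \bigoplus_iX(\{i\}).}
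\]
The unlabeled maps are inclusions and projections, and $\lambda$ is $t_1\cdots t_{i-1}$ on the summand $X(\{i\})$. The left square commutes because
\[
t_1\cdots t_q-1=\sum_it_1\cdots t_{i-1}f_i.
\]
The right square commutes because each $f_i$ enlarges $\sigma$. Both horizontal composites are the identity. All of this holds in the homotopy category of functors of $X$, so the claim follows on taking cofibers.

\medskip\noindent
3. Let $X=\boxtimes_eQ$, a cube on the set of half-edges. By step 1, $\Sp\cN(\cG)$ is obtained from $X$ by applying $\Phi$ to the half-edges at each vertex in turn. By step 2, it has as a retract the result of applying $W$ instead. That result is $\Sigma^{|V|}\tfib(X\wedge1_\cK)$, where $\cK$ consists of the sets of half-edges with at most one member at each vertex.

Applying \eqref{wire} to each edge identifies $\tfib(X\wedge 1_\cK)$ with the total fiber of the restriction of $1_\cK$ to unions of whole edges. This is $\theta(\Match(\cG))$. The last assertion now follows from Proposition \ref{match}.
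\end{proof}

\section{Heisenberg Extensions}
\subsection{Euler Classes and Transfers}
Let $\Lambda$ be a lattice of rank $D\geq2$ with coordinates $x_1,\ldots,x_D$.

\begin{definition}
For $\ell\geq0$, let $\wti\Lambda_\ell$ be the set $\Lambda\times\bigwedge^2\Lambda$ with the product
\[
(v,z)(v',z')=(v+v',\,z+z'+p^\ell v\wedge v').
\]
Let $G_{k,\ell}$ be its quotient $(\Lambda/p^k)\times(\bigwedge^2\Lambda/p^{k+\ell})$, a finite $p$-group.
\end{definition}

Automorphisms of $\Lambda$ act on both groups. Throughout this section $\ell$ is arbitrary, $c\geq1$, and
\[
s=2c+1,\qquad k=5c+2,\qquad G=G_{k,\ell},\qquad V_c=\Lambda/p^c.
\]
Let $\chi_i$ be the character of $G$ that sends $g$ to $\exp(2\pi\sqrt{-1}\,x_i(g)/p^c)$. Let $y_i\in MU^2(BG)$ be its Euler class.

The next proposition is where the height enters.

\begin{prop}\label{ranktwo}
Let $a=x_i$ and $b=x_{i'}$ with $i\neq i'$. For $\mu\in\Z/p^{k-s}$, put
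\[
G_\mu=\{g\in G\mid p^sb(g)\equiv\mu a(g)\bmod p^{k-s}\}.
\]
Modulo $I$, the class $y_i$ is a sum of transfers from the subgroups $G_\mu$.
\end{prop}
\begin{proof}
On the subgroup $\{b=0\}$, which has index $p^k$, the formula $(v,z)\mapsto\exp(2\pi\sqrt{-1}\,z_{ii'}/p^{k+\ell})$ defines a character. Let $\rho$ be the induced representation of $G$. Elements with $a=b=0$ act on $\rho$ by scalars. The commutator of $g$ and $h$ acts by the scalar
\[
\omega(g,h)=\exp\big(4\pi\sqrt{-1}\,(a(g)b(h)-b(g)a(h))/p^k\big).
\]
Let $X=\mathbb{P}(\rho)$. Two elements that fix a common point of $X$ satisfy $\omega(g,h)=1$. If $a(g)$ has order at least $p^r$, then $\omega(g,-)$ takes at least $p^r$ values, so each eigenspace of $g$ has at least $p^r$ translates. The fixed set $X^g$ then has real dimension at most $2p^{k-r}-2$.

Let $X_r\subset X$ be the set of points whose stabilizer $H$ satisfies $|a(H)|\geq p^r$. Choose a $G$-CW structure on $X$. The $X_r$ are subcomplexes, $X_0=X$, and $\dim X_r\leq 2p^{k-r}-2$.

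\medskip\noindent
1. There is a $G$-map from $X_{k-s}$ to a finite $G$-set $\Omega$ whose stabilizers are among the $G_\mu$.

A point of $X_{k-s}$ is fixed by some $g$ with $a(g)=p^s$. If $g'$ is another such element, then $\omega(g,g')=1$ gives $b(g)\equiv b(g')\bmod p^{k-s}$. Sorting points by this residue $\mu$ divides $X_{k-s}$ into disjoint closed invariant subsets $X(\mu)$.

Choose $g_\mu\in G$ with $a(g_\mu)=p^{2s}$ and $b(g_\mu)=p^s\mu$. For $g$ as above, $g^{p^s}$ and $g_\mu$ act in the same way on $X$. So $g_\mu$ fixes $X(\mu)$ pointwise. Send a point of $X(\mu)$ to the eigenspace of $g_\mu$ containing it. The group $G$ permutes these eigenspaces, and the stabilizer of each one is $\ker\omega(g_\mu,-)=G_\mu$.

\medskip\noindent
2. Let $w_r$ be the Euler class of the character $g\mapsto\exp(2\pi\sqrt{-1}\,a(g)/p^{k-r})$. Thus $w_{r+1}=[p](w_r)$ and $w_{k-c}=y_i$. Put
\[
\Pi_r=\prod_{j=0}^rw_j^{2p^{k-j}}.
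\]
We claim that $\Pi_{k-s-1}$ is a sum of transfers from the $G_\mu$.

The complex $X_r$ is obtained from $X_{r+1}$ by attaching cells in fewer than $2p^{k-r}$ dimensions. The class $w_r$ restricts to zero on the stabilizer of each of these cells. Hence $\Pi_{k-s-1}$ kills the Borel cohomology of the pair $(X,X_{k-s})$ with coefficients in any local system of $MU$-modules on $BG$.

Take coefficients in $MU\wedge S^\Omega$. By step 1 the class $a_\Omega$ vanishes on $X_{k-s}$, so $\Pi_{k-s-1}a_\Omega$ vanishes on $X$. The projective bundle theorem gives a section of $MU\wedge X_+\to MU$. Thus $\Pi_{k-s-1}a_\Omega$ vanishes on $BG$, which is the claim.

\medskip\noindent
3. Now work modulo $I$. The series $[p](y)$ is then divisible by $y^{p^2}$, so $w_{r-1}^{p^2}$ divides $w_r$.

We show by induction that $\Pi_r$ divides $w_r^{4p^{k-r}}$ for $r<k$. This is clear for $r=0$. If it holds for $r-1$, then $\Pi_{r-1}$ divides $w_r^{4p^{k-r-1}}$, and the induction step follows from
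\[
4p^{k-r-1}+2p^{k-r}\leq4p^{k-r}.
\]
In particular $\Pi_{k-s-1}$ divides $w_{k-s-1}^{4p^{s+1}}$. Finally, $y_i=w_{k-c}$ is divisible by the power of $w_{k-s-1}$ with exponent $p^{2(s+1-c)}=p^{s+3}$, and $p^{s+3}\geq4p^{s+1}$. So $\Pi_{k-s-1}$ divides $y_i$.
\end{proof}

\subsection{A Uniform Bound}
Let
\[
\Omega_c(\Lambda)=\coprod_CV_c/C,
\]
where $C$ runs over the cyclic subgroups of order $p^c$ in $V_c$. Let $G_C\subset G$ be the preimage of $C$, and let $J\subset MU^*(BG)$ be the ideal of transfers from the $G_C$.

\begin{prop}\label{ideal}
There is a homogeneous element $f\in J$ such that $y_i^{D^2+D}\in(f)+I$ for all $i$.
\end{prop}
\begin{proof}
We first show that $y_i^{D-1}\in J+I$. Multiply the expressions for $y_i$ given by Proposition \ref{ranktwo} for all $i'\neq i$. By the double coset formula, the result is a sum of transfers from subgroups defined by congruences
\[
p^sx_{i'}\equiv\mu_{i'}x_i\bmod p^{k-s}\qquad(i'\neq i).
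\]
Let $w\in\Lambda$ have coordinates $x_i(w)=p^s$ and $x_{i'}(w)=\mu_{i'}$, and let $w_0$ be a primitive vector on the line through $w$. A solution $v$ of the congruences satisfies $p^sv\in\Z w_0+p^{k-s}\Lambda$. Since $\Lambda/\Z w_0$ is torsion-free and $k-2s=c$, we get $v\in\Z w_0+p^c\Lambda$. So each of these subgroups lies in some $G_C$, and $y_i^{D-1}\in J+I$.

Let $\varphi$ be a homogeneous integer polynomial of degree $D$ that lifts the norm form of $\F_{p^D}$ over $\F_p$. It has no nontrivial zero modulo $p$. Put
\[
f_0=\varphi(y_1^D,\ldots,y_D^D)\in J+I.
\]
Let $v$ generate $C$. On $G_C$ we have $y_i=[x_i(v)](y)$, where $y$ is the Euler class of a faithful character of $C$. Since $v$ is nonzero modulo $p$, the restriction of $f_0$ is $y^{D^2}$ times a unit of $MU^*[\![y]\!]$. Thus $y_i^{D^2}=f_0g_C$ on $G_C$ for some $g_C$.

Write $y_i^D\equiv\sum_C\tr(h_C)$ modulo $I$. Frobenius reciprocity gives
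\[
y_i^{D^2+D}\equiv f_0\sum_C\tr(h_Cg_C)\bmod I.
\]
Any homogeneous $f\in J$ congruent to $f_0$ modulo $I$ has the required property.
\end{proof}

It is essential in the next statement that $\Omega_c(\Lambda)$ appears only once and that $N_0$ does not depend on $c$.

\begin{prop}\label{null}
Let $F$ have type at least $2$. There is an integer $N_0$, depending only on $F$ and $D$, such that for all $c$ and $\ell$ the map
\[
F\wedge a_{\Omega_c(\Lambda)}\wedge a_{V_c}^{\wedge N_0}
\]
of local systems on $BG$ is $MU$-null.
\end{prop}
\begin{proof}
Write $\Omega=\Omega_c(\Lambda)$. Choose $h$ so that $p^h$ and $v_1^h$ act as zero on $MU\wedge F$. Let $A$ be the fiber of multiplication by $f$ on the local system $MU\wedge F$. Since $f\in J$ annihilates $MU\wedge a_\Omega$, the map $MU\wedge F\wedge a_\Omega$ lifts to a map
\[
MU\wedge F\longrightarrow A\wedge S^\Omega.
\]
It therefore suffices to make $A\wedge a_{V_c}^{\wedge N_0}$ null.

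The elements $f^2$, $p^h$, and $v_1^h$ act as zero on $A$. By Proposition \ref{ideal}, so does $y_i^e$, where $e=2h(D^2+D)$. Let $Z_i$ be the unit sphere in $\chi_i^{\oplus e}$. By the Thom isomorphism, $A\wedge(Z_i)_+\to A$ has a section. Composing these sections gives one for $A\wedge(Z_1\times\cdots\times Z_D)_+\to A$.

The product is a free $V_c$-complex of dimension less than $N_0=2eD$. It therefore maps equivariantly to the join $V_c^{*N_0}$, which is $(N_0-2)$-connected. Hence $A\wedge a_{V_c}^{\wedge N_0}$ is null.
\end{proof}

\section{The Retraction}
\subsection{Extending a Class over a Finite Group}
Fix a finite spectrum $F$ of type at least $2$, a lattice $L$ with an action of $\Z^m$, and an integer $c_0\geq0$. Put
\[
\Gamma_0=L\rtimes\Z^m,\qquad B=B(\Gamma_0/p^{c_0}L),\qquad Y=S[B\Gamma_0].
\]
Thus $Y$ is a local system on $B$ whose fibers are suspension spectra of tori. Let $M=N(m+1)$ and choose any $d\geq2M$. Let $\Lambda=L\oplus\Z^d$, where $\Z^m$ acts trivially on $\Z^d$, and let $D$ be its rank. Put
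\[
\Gamma=\Lambda\rtimes\Z^m=\Gamma_0\times\Z^d,\qquad \wti\Gamma=\wti\Lambda_\ell\rtimes\Z^m,\qquad\widehat G=G_{k,\ell}\rtimes\Z^m.
\]
For $c_0\leq c\leq k$ there is a commutative diagram
\[
\xymatrix{B\wti\Gamma\ar[r]\ar[d]&B\widehat G\ar[d]&\\ B\Gamma\ar[r]&B(\Gamma/p^c\Lambda)\ar[r]&B.}
\]

On $B\Gamma_0$ the local system $Y$ has a tautological section $S\to Y$. Its product with the coordinate classes $\xi_1,\ldots,\xi_d$ of $T^d=B\Z^d$ is a map
\[
x:S\longrightarrow\Sigma^dY
\]
of local systems on $B\Gamma$. It is adjoint to the map $S[B\Gamma]=Y\wedge T^d_+\to\Sigma^dY$ that collapses $T^d$ to its top cell.

\begin{prop}\label{extend}
There is an integer $k\geq c_0$ with the following property. For every $\ell$ and either choice of $R$, there is a map
\[
\wti x:F\longrightarrow R\wedge F\wedge\Sigma^dY
\]
of local systems on $B\widehat G$ whose pullback to $B\wti\Gamma$ is $F\wedge x$ followed by the unit of $R$.
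\end{prop}
\begin{proof}
We will factor $F\wedge x$, extend one factor over a skeleton, and use Proposition \ref{null} to lift the other factor to that skeleton.

\medskip\noindent
1. Choose $c_1\geq1$ so that $p^{c_1}$ kills $F$. For $1\leq j\leq M$, let $\Lambda_j\cong\Z^2$ be the quotient of $\Gamma$ given by the coordinates $2j-1$ and $2j$ of $\Z^d$. Let $\Omega^j=\Omega_{c_1}(\Lambda_j)$.

The homotopy orbit space of $\Lambda_j$ acting on $\Omega^j$ is a disjoint union of tori, each covering $B\Lambda_j$ with degree $p^{c_1}$. The stable cohomotopy class $\xi_{2j-1}\xi_{2j}$ pulls back to a multiple of $p^{c_1}$ on each of them. So $F\wedge\xi_{2j-1}\xi_{2j}$ factors through $F\wedge a_{\Omega^j}$. Put
\[
C=\bigwedge_{j=1}^MS^{\Omega^j},\qquad a=\bigwedge_{j=1}^Ma_{\Omega^j}:S\longrightarrow C.
\]
We obtain a map $x':F\wedge C\to F\wedge\Sigma^dY$ on $B\Gamma$ such that $F\wedge x\simeq x'\circ(F\wedge a)$.

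\medskip\noindent
2. Let $N_0$ be given by Proposition \ref{null}, and let $Z_c=V_c^{*MN_0}$. The group $\Gamma/p^c\Lambda=V_c\rtimes\Z^m$ acts affinely on $V_c$, and hence on $Z_c$. We claim that for some $c\geq\max(c_0,c_1)$ there is a map
\[
z:F\wedge C\wedge(Z_c)_+\longrightarrow F\wedge\Sigma^dY
\]
on $B(\Gamma/p^c\Lambda)$ whose pullback to $B\Gamma$ is the projection to $F\wedge C$ followed by $x'$.

The map $x'$ is a section of $\cH=\Hom(F\wedge C,F\wedge\Sigma^dY)$. This local system is defined on $B(\Gamma/p^c\Lambda)$ for all $c\geq\max(c_0,c_1)$. Its fibers are bounded below and their homotopy groups are finite $p$-groups.

For a finite $p$-group $A$ with an action of some $\Gamma/p^c\Lambda$, the map
\[
\colim_cH^*(\Lambda/p^c;A)\longrightarrow H^*(\Lambda;A)
\]
is an isomorphism \cite[I.2.6]{serre}. By the Hochschild--Serre spectral sequence, the same is true for $\colim_cH^*(\Gamma/p^c\Lambda;A)\to H^*(\Gamma;A)$. Put $b=MN_0+m+D$. Induction over the finite Postnikov tower of $\tau_{\leq b}\cH$ shows that the truncation of $x'$ comes from a section of $\tau_{\leq b}\cH$ on $B(\Gamma/p^c\Lambda)$ for some $c$.

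The homotopy orbit spaces of $Z_c$ for $\Gamma/p^c\Lambda$ and for $\Gamma$ are both equivalent to complexes of dimension less than $b$, since $V_c$ acts freely on $Z_c$. On such a complex, $\cH$ and $\tau_{\leq b}\cH$ have the same homotopy classes of sections. This gives $z$ and its compatibility with $x'$.

\medskip\noindent
3. Fix this $c$, and let $k=5c+2$ and $G=G_{k,\ell}$. On $B\widehat G$ consider the maps
\[
\alpha_j=a_{\Omega^j}\wedge a_{V_c}^{\wedge N_0}\qquad(1\leq j\leq M).
\]
A cyclic subgroup of $V_c$ has cyclic image in $\Lambda_j/p^{c_1}$, so there is a $G$-map $\Omega_c(\Lambda)\to\Omega^j$. By Proposition \ref{null}, each $F\wedge\alpha_j$ is $MU$-null on $BG$. It therefore lifts along $\overline{MU}\to S$. By the choice of $N$, the smash product of $F$ with any $N$ of the $\alpha_j$ is $R$-null on $BG$.

The torus $B\Z^m$ is covered by $m+1$ open sets whose inclusions are null-homotopic. The preimage of each of them maps to $B\widehat G$ through the fiber $BG$, up to homotopy. A composite of $m+1$ maps of local systems is null if the $i$th map is null on the $i$th set of an open cover. Since $M=N(m+1)$, the map
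\[
F\wedge\alpha_1\wedge\cdots\wedge\alpha_M=F\wedge a\wedge a_{Z_c}
\]
is $R$-null on $B\widehat G$. Hence $F\wedge a$ lifts to a map
\[
\sigma:F\longrightarrow R\wedge F\wedge C\wedge(Z_c)_+.
\]
Put $\wti x=(R\wedge z)\circ\sigma$. On $B\wti\Gamma$, step 2 identifies this with $x'\circ(F\wedge a)$ followed by the unit, and step 1 finishes the proof.
\end{proof}

\subsection{The Splitting}
We keep the notation of the previous subsection. For a map of spaces $X\to B$ and a group $\Delta$ equal to $\Gamma_0$, $\Gamma$, $\wti\Gamma$, or $\widehat G$, write $X_\Delta$ for the homotopy pullback $X\times_BB\Delta$.

\begin{prop}\label{transport}
Let $\iota:F\to\Sp X_{\Gamma_0}$ be $R$-split for both choices of $R$. For $k$ as above and $\ell$ sufficiently large, there is a map
\[
\Sigma^dF\longrightarrow\Sp X_{\widehat G}
\]
that is $R$-split for both choices of $R$ and whose composite with $\Sp X_{\widehat G}\to S$ is null.
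\end{prop}
\begin{proof}
We construct the map first. The homomorphisms $\wti\Lambda_\ell\to\wti\Lambda_{\ell+1}$ given by $(v,z)\mapsto(v,pz)$ make the spaces $B\wti\Gamma$ into a direct system of torus bundles over $B\Gamma$. The colimit of the fibers has the mod $p$ homology of a point. So
\[
\colim_\ell F\wedge S[B\wti\Gamma]\simeq F
\]
as local systems on $B\Gamma$. Since $F$ and $B\Gamma$ are finite, $F\wedge S[B\wti\Gamma]\to F$ has a section for large $\ell$. Equivalently, the evaluation map $F^\vee\wedge F\to S$ lifts to $S[B\wti\Gamma]$.

For any spectrum $A$, every map from a suspension of $F$ to $A$ factors through the evaluation $F^\vee\wedge F\wedge A\to A$, by the triangle identity for duals. It follows that every map $\Sigma^dF\to\Sp X_\Gamma$ lifts to $\Sp X_{\wti\Gamma}$. We have $X_\Gamma=X_{\Gamma_0}\times T^d$. Smash $\iota$ with the standard stable inclusion $S^d\to T^d_+$ of the top cell, lift the result, and compose with $X_{\wti\Gamma}\to X_{\widehat G}$. This gives
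\[
\iota':\Sigma^dF\longrightarrow\Sp X_{\wti\Gamma}\longrightarrow\Sp X_{\widehat G}.
\]
Its composite to $S$ is null because $S^d\to T^d_+\to S$ is null.

Next we construct the retraction. The class $\wti x$ of Proposition \ref{extend} is adjoint to a map
\[
S[B\widehat G]\longrightarrow R\wedge\End(F)\wedge\Sigma^dY
\]
on $B$. Smashing with $S[X]$ and taking the colimit over $B$ gives
\[
r:\Sp X_{\widehat G}\longrightarrow R\wedge\End(F)\wedge\Sigma^d\Sp X_{\Gamma_0}.
\]
The restriction of $r$ to $X_{\wti\Gamma}$ is the projection to $X_\Gamma$, followed by the collapse of $T^d$ to its top cell, followed by the unit of $R\wedge\End(F)$. So $r\iota'$ is $\Sigma^d\iota$ followed by that unit.

Now apply a retraction $\Sp X_{\Gamma_0}\to R\wedge F$ for $\iota$, the multiplication of $R$, and the action of $\End(F)$ on $F$. This carries $r\iota'$ to the unit map $\Sigma^dF\to R\wedge\Sigma^dF$. Thus $\iota'$ is $R$-split.
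\end{proof}

\begin{thm}\label{main}
Let $F$ have type at least $2$. For every sufficiently large $d$ there are a finite $p$-group $G$ and a map $\Sigma^dF\to\Si BG$ that is both $MU$-split and $L_nS$-split.
\end{thm}
\begin{proof}
By Proposition \ref{split}, after suspending $F$ we may assume that it is a retract of $\Sp B(L\rtimes\Z^m)$ with $\Z^m$ acting unipotently. Apply Proposition \ref{transport} with $c_0=0$ and $X=B=B\Z^m$. We obtain a finite $p$-group $G_1$ and an $R$-split map
\[
\Sigma^{d_1}F\longrightarrow\Sp B(G_1\rtimes\Z^m).
\]
The action on $G_1$ is induced by a unipotent action on a lattice. It therefore factors through $P=(\Z/p^{c_0})^m$ for some $c_0$.

Apply Proposition \ref{transport} again, to the spectrum $\Sigma^{d_1}F$. This time take the lattice to be $\Z^m$ and the acting group to be trivial, so that $\Gamma_0=\Z^m$ and $B=BP$. Take $X=B(G_1\rtimes P)$, so that $X_{\Gamma_0}=B(G_1\rtimes\Z^m)$. For every $d_2\geq2N$ we obtain a finite $p$-group $G_2$ with a surjection to $P$, and an $R$-split map
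\[
\Sigma^{d_1+d_2}F\longrightarrow\Sp B(G_1\rtimes G_2).
\]
Its composite to $S$ is null, so it factors through the reduced suspension spectrum. Take $G=G_1\rtimes G_2$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Theorem \ref{main} shows that 1 implies 2, and clearly 2 implies 3. Assume 3. The spectrum $\Si BG$ is rationally trivial, so $F$ is too. The $p$-adic $K$-theory of $F$ is then finite. Up to a shift it is also a summand of $\wti K^*(BG;\Z_p)$, which is torsion-free by Atiyah's theorem \cite{atiyah}. So it vanishes, and $F$ has type at least $2$.
\end{proof}

\begin{example}
Let $h\geq2$. The periodicity theorem \cite{hs} gives finite spectra $F$ with
\[
MU_*F\cong MU_*/(p^{a_0},v_1^{a_1},\ldots,v_{h-1}^{a_{h-1}}),
\]
where $a_0$ can be prescribed and the other exponents are large. Theorem \ref{main} gives a single finite $p$-group $G$ such that a shift of this module is a summand of $MU_*(BG)$ and of $MU^*(BG)$. For every $n\geq h$, the module $E_n^*(BG)$ then has a cyclic summand of exponent $p^{a_0}$ with associated prime $(p,u_1,\ldots,u_{h-1})$. Its parity can be chosen by varying $d$.
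\end{example}

\subsection{Relation to Character Theory}
It remains to prove Theorem B. The existence of retracts follows from Theorem \ref{main} by duality. The obstruction comes from the character map to height one.

Let $n\geq2$ and $E'=L_{K(1)}E_n$. We use the following results of \cite{tgcm}. There is a flat $E'^0$-algebra $C_1$ such that $E'^0/p\to C_1/p$ is faithfully flat. For every finite group $G$ there is an isomorphism
\begin{equation}\label{char}
C_1\otimes_{E_n^0}E_n^*(BG)\cong\prod_{[\alpha]}C_1\otimes_{E'^0}E'^*(BC(\alpha)).
\end{equation}
Here $[\alpha]$ runs over the conjugacy classes of maps $\Z_p^{n-1}\to G$, and $C(\alpha)$ is the centralizer of the image of $\alpha$.

\begin{prop}\label{torsionfree}
The module \eqref{char} has no $p$-torsion.
\end{prop}
\begin{proof}
The spectrum $E'$ is a module over $v_1^{-1}MU$, so $E'/p$ is a retract of $(v_1^{-1}MU/p)\wedge E'$. By \cite{wurgler}, the latter is a wedge of suspensions of $K(1)$. Hence so is $E'/p$ \cite{hs}, and the suspensions are even because $E'_*/p$ is even.

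For a finite group $H$, Atiyah's theorem shows that $K(1)^*(BH)$ is even. Thus $(E'/p)^*(BH)$ is even. Multiplication by $p$ is then injective on the even part of $E'^*(BH)$ and surjective on the odd part. The odd part is derived $p$-complete, so it vanishes. The proposition follows from the flatness of $C_1$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Suppose that $F$ is rationally trivial and that $L_{K(n)}F$ is a retract of $L_{K(n)}\Sp BG$. Then
\[
C_1\otimes_{E_n^0}E_n^*(F)\cong C_1\otimes_{E'^0}E'^*(F)
\]
is a $p$-power torsion summand of \eqref{char}. It vanishes by Proposition \ref{torsionfree}. Faithful flatness modulo $p$ gives $E'^*(F)/p=0$. Since a power of $p$ kills $F$, we get $E'^*(F)=0$. As $E'/p$ is a nonzero wedge of suspensions of $K(1)$, the spectrum $F$ is $K(1)$-acyclic.

Conversely, suppose that $F$ has type at least $2$. So does the self-dual spectrum $\End(F)$. By Theorem \ref{main} there are an integer $d$ and finite $p$-groups $G$ and $G'$ such that, $K(n)$-locally, $\Sigma^dF$ is a retract of $\Sp BG$ and $\Sigma^d\End(F)$ is a retract of $\Sp BG'$.

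The spectrum $L_{K(n)}\Sp BG'$ is self-dual in the $K(n)$-local category \cite{strickland}. So $\Sigma^{-d}\End(F)$ is also a $K(n)$-local retract of it. Smashing the two retractions shows that $F\wedge\End(F)$ is a $K(n)$-local retract of $\Sp B(G\times G')$. Finally, $F$ is a retract of $F\wedge\End(F)$.
\end{proof}

\end{document}
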